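\documentclass[11pt]{amsart}
\usepackage[marginratio=1:1,height=665pt,width=480pt,tmargin=70pt]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
\newtheorem*{corB}{Corollary \ref{cor:npc}}
\newtheorem*{corC}{Corollary \ref{cor:aspherical}}
\newtheorem*{corD}{Corollary \ref{cor:einstein}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
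\newcommand{\cR}{\mathcal{R}}
\newcommand{\tM}{\widetilde M}
\newcommand{\hZ}{\widehat Z}
\newcommand{\exd}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Totally geodesic hypersurfaces in closed analytic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the closed real-analytic Riemannian manifolds of dimension at least three that contain infinitely many complete totally geodesic hypersurfaces. No assumption is made on the curvature. Either a finite cover carries a totally geodesic foliation, possibly with an axis, or the universal cover is the completion of a warped product whose fiber is a surface or a space form. In all other manifolds every such hypersurface is closed. It follows that the finiteness theorem of Filip, Fisher and Lowe extends from negative curvature to nonpositive curvature of rank one, which answers a question of theirs. It also extends to every analytic metric on a closed aspherical manifold with word-hyperbolic fundamental group.
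\end{abstract}

\subjclass[2020]{Primary: 53C24, 53C40; Secondary: 53C12, 53C25, 32C05}
\keywords{totally geodesic hypersurface, warped product, path geometry, rank one manifold, rigidity}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In dimension at least three a generic Riemannian metric has no totally geodesic hypersurface, whereas a space form has one tangent to every hyperplane. By Cartan's axiom of planes the latter property characterizes constant curvature. This article concerns the closed manifolds between these two extremes which still have infinitely many totally geodesic hypersurfaces.

The question has been studied mainly in negative curvature. Zeghib \cite{Zeg91} proved finiteness and closedness for hypersurfaces without self-intersections. A closed hyperbolic manifold with infinitely many closed immersed ones is arithmetic, by Bader, Fisher, Miller and Stover \cite{BFMS21} and, in dimension three, Margulis and Mohammadi \cite{MM22}. After earlier work of Lowe \cite{Low23}, it was shown by Filip, Fisher and Lowe \cite{FFL24} that a closed, analytic, negatively curved manifold with infinitely many closed totally geodesic hypersurfaces is hyperbolic. In dimensions other than $134$ and the multiples of $4$ they reach the same conclusion from a single complete non-closed hypersurface. Their proof rests on the Anosov property of the geodesic flow. Analogues for magnetic systems and for products, again under curvature hypotheses, appear in \cite{MRT26} and \cite{Han26}.

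In Remark (iv) of their introduction, Filip, Fisher and Lowe ask for an extension to nonpositively curved manifolds of rank one. They point out that it fails for smooth metrics and announce work on the analytic case. We are not aware of a proof in the literature. Without curvature hypotheses, the closest results we know are Ghys's classification of totally geodesic foliations of codimension one \cite{Ghy83} and Nikolayevsky's classification of homogeneous spaces containing a totally geodesic hypersurface \cite{Nik15}.

We have three goals. The first is to determine all closed analytic manifolds with infinitely many complete totally geodesic hypersurfaces, with no hypothesis on curvature, dynamics or symmetry. The second is to deduce the answer in nonpositive curvature, in every rank. The third is to show that in the theorem of \cite{FFL24} negative curvature can be replaced by a condition on the homotopy type alone.

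\subsection{Intersections of hypersurfaces: a first look}

Our method is taken from the work of Kry\'nski and Makhmali on Lewy curves \cite[\S3.4, \S3.5]{KM24}. They intersect the hypersurfaces given by the double fibration of a para-CR structure. If the resulting curves form a path geometry, then the partial intersections are totally aligned with it, i.e.\ they contain each path that is tangent to them. A totally aligned surface gives an eigenvector of the torsion of the path geometry. Two families of such surfaces only diagonalize the torsion, while an excess of eigenvectors forces it to vanish and leads to flatness.

We apply this to the path geometry of geodesics, whose torsion is the trace-free part of the Jacobi operator. Let $\nu_1,\nu_2$ be unit normal fields of two totally geodesic foliations that are neither tangent nor perpendicular, and let $\cD$ be their span. The leaves intersect in totally geodesic submanifolds tangent to $\cD^\perp$. For a section $Y$ of $\cD^\perp$, both $\nu_1$ and $\nu_2$ are eigenvectors of the Jacobi operator $R(\cdot,Y)Y$ and of the transpose of
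\[
C_Y\colon \cD\to\cD,\qquad C_Ye=(\nabla_eY)^{\cD}.
\]
The Jacobi operator is symmetric, so it is scalar on $\cD$. The operator $C_Y$ need not be symmetric, but a third foliation with normal in $\cD$ makes it scalar too, and the metric is then a warped product. We show that any three foliations at oblique angles have this effect.

The remaining case is that of one-parameter families of hypersurfaces. Such a family could have an envelope, near which only two of its members pass through a point. We exclude envelopes in closed manifolds by following geodesics inside the intersection of two nearby members until a third member appears.

\subsection{Outline of the article and main results}

In \S\ref{sec:prelim} we describe the space of totally geodesic hypersurfaces. As in \cite{FFL24}, the starting point is that it is an analytic set. We also define a \emph{totally geodesic pencil}. This is a foliation by totally geodesic hypersurfaces whose leaves are allowed to meet, like the pages of a book, along an axis of codimension two.

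In \S\ref{sec:three} we prove the local statement on three foliations and extend the resulting warped product to the universal cover. In \S\ref{sec:one} we treat one-parameter families and obtain our main result.

\begin{thmA}
Let $M$ be a closed analytic Riemannian manifold of dimension $n\geq3$. Then $M$ contains infinitely many complete totally geodesic hypersurfaces if and only if at least one of the following holds:
\begin{itemize}
\item[(a)] A finite cover of $M$ carries a totally geodesic pencil.
\item[(b)] One has $\tM\setminus A=N\times_wF$, where $F$ is complete and simply connected, and is a surface or a space form of dimension at least three. Either $A$ is empty, or $F$ is a round sphere and $A$ is a totally geodesic submanifold of codimension at least three along which $w$ tends to zero. A subgroup of finite index in $\pi_1(M)$ preserves this decomposition.
\end{itemize}
If neither holds, then every complete totally geodesic hypersurface of $M$ is closed.
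\end{thmA}

The base $N$ may be a point, which is the case of constant curvature. In \S\ref{sec:rigidity} we examine the two alternatives under additional hypotheses. The first consequence answers the question from \cite{FFL24}.

\begin{corB}
A closed analytic manifold $M$ of dimension $n\geq 3$ and nonpositive sectional curvature contains infinitely many complete totally geodesic hypersurfaces if and only if $\tM$ has a Riemannian factor which is a line, a surface or a hyperbolic space. In particular, if $M$ has rank one and is not hyperbolic, then these hypersurfaces are finite in number and closed.
\end{corB}

The second consequence applies, for instance, to every analytic metric on a closed manifold that admits some metric of negative curvature.

\begin{corC}
Let $M$ be a closed aspherical manifold of dimension $n\geq3$ with word-hyperbolic fundamental group. An analytic metric on $M$ with infinitely many complete totally geodesic hypersurfaces, or with a non-closed one, is hyperbolic. If infinitely many of them are closed, then it is arithmetic.
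\end{corC}

Lastly, for Einstein metrics no regularity hypothesis is needed.

\begin{corD}
A closed Einstein manifold $M$ of dimension $n\geq3$ and nonpositive scalar curvature contains infinitely many complete totally geodesic hypersurfaces if and only if $\tM$ has a Riemannian factor which is a line or a hyperbolic space of dimension at least two.
\end{corD}

\subsection{Conventions}

Throughout, $M$ is a closed connected real-analytic manifold of dimension $n\geq3$ with an analytic metric $g=\ip{\cdot}{\cdot}$. Its universal cover is $\tM$ and $\Gamma=\pi_1(M)$. Distributions and vector fields are analytic unless stated otherwise, and open sets are nonempty. Hyperbolic means of constant negative curvature. Hypersurfaces are immersed, and two complete ones are identified when they have the same set of tangent hyperplanes. We write $\BB^k$ for an open ball in $\RR^k$.

We set $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and define the curvature operator by $\ip{\cR(X\wedge Y)}{V\wedge W}=\ip{R(X,Y)W}{V}$. Tensors are extended to complex vectors by complex linearity. A distribution is \emph{autoparallel} if it is integrable with totally geodesic leaves. The orthogonal projection of $X$ to $\cD$ is $X^\cD$. The symbols $\grad$ and $\Hess$ always refer to the induced metric of a hypersurface.

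\section{Preliminaries on totally geodesic hypersurfaces and warped products}\label{sec:prelim}

This section collects the facts about families of totally geodesic hypersurfaces and about warped products that are used later, and gives examples for both alternatives of the main theorem.

\subsection{Families of totally geodesic hypersurfaces}

Let $Z\subset\PP T^*M$ be the set of hyperplanes tangent to germs of totally geodesic hypersurfaces. Let $\cH$ be the distribution of rank $n-1$ on $\PP T^*M$ whose value at $\Pi$ is the horizontal lift of $\Pi$. A hypersurface is totally geodesic if and only if its tangent hyperplanes form an integral manifold of $\cH$. Hence $Z$ is the disjoint union of the maximal connected $(n-1)$-dimensional integral manifolds of $\cH$, which we call its \emph{leaves}. The first assertion below is from \cite{FFL24}.

\begin{proposition}\label{prop:Z}
The set $Z$ is a closed analytic subset of $\PP T^*M$, and its leaves are complete in the metric induced from $M$. Every point of $Z$ has an analytic chart $\BB^{n-1}\times\BB^n$ in which $Z=\BB^{n-1}\times S$, where $S\subset\BB^n$ is an analytic set and each slice $\BB^{n-1}\times\{s\}$, $s\in S$, is open in a leaf.
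\end{proposition}

\begin{proof}
Choose locally an orthonormal basis $e_i(\Pi)$ of $\Pi$ depending analytically on $\Pi$. The second fundamental form of $y\mapsto\exp(\sum y^ie_i(\Pi))$ is analytic in $(y,\Pi)$. Its Taylor coefficients in $y$ extend holomorphically to a common complex neighborhood, and $Z$ is their real zero set. Thus $Z$ is closed and analytic.

Transport $\Pi\in Z$ in parallel along a geodesic tangent to $\Pi$. The resulting analytic curve lies in $Z$ for small times, hence for all times, and it is tangent to $\cH$. So the leaves are complete. Finally, let $\Pi$ range over a transversal $\BB^n$ to $\cH$ and send $(y,\Pi)$ to the parallel translate of $\Pi$ along $\tau\mapsto\exp(\tau\sum y^ie_i(\Pi))$, $0\leq\tau\leq1$. This is the required chart.
\end{proof}

The complete totally geodesic hypersurfaces are therefore the leaves of $Z$, and the closed ones are the compact leaves. Let $m$ be the largest dimension of the sets $S$, with $m=0$ if $Z$ is empty. If $m=0$, then $Z$ is a compact $(n-1)$-manifold, so it has finitely many leaves, all compact. If $m\geq1$, there are uncountably many leaves, since a leaf meets $S$ in a countable set.

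Let $\pi(y,t)$ be an analytic family of totally geodesic immersions $y\mapsto\pi(y,t)$ of codimension one, with unit normals $\nu(y,t)$. We call $f=\ip{\partial_t\pi}{\nu}$ the \emph{Jacobi function} of the family. For $X$ tangent to the hypersurfaces one has
\begin{equation}\label{eq:jacobi}
\nabla_{\partial_t}\nu=-\grad f,\qquad \nabla_X\grad f=-fR(X,\nu)\nu .
\end{equation}
The first identity follows by differentiating $\ip{\nu}{\partial_{y^i}\pi}=0$ and using $\nabla_X\nu=0$. The second follows from the first, since $R(X,Y)\nu=0$ for $X,Y\perp\nu$. Where $f\neq0$ the family is a foliation, and for every vector $X$
\begin{equation}\label{eq:normal}
\nabla_X\nu=\ip{X}{\nu}H,
\end{equation}
with $H=-\grad\log|f|$.

\begin{definition}
A \emph{normal field} is a real or complex vector field $\nu$ on an open subset of $M$ such that $\ip\nu\nu=1$ and \eqref{eq:normal} holds for some vector field $H$. Two vectors are \emph{oblique} if they are neither proportional nor orthogonal.
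\end{definition}

Real normal fields are the unit normals of totally geodesic foliations. Complex ones are needed only in Proposition \ref{prop:immersion}.

\begin{definition}\label{def:pencil}
A \emph{totally geodesic pencil} on $M$ consists of a closed embedded totally geodesic submanifold $A$ of codimension two with flat normal bundle, called the axis, and an analytic foliation of $M\setminus A$ by totally geodesic hypersurfaces. Near each point of $A$ the leaves are required to be the sets $\{\exp(re(a))\mid a\in A,\ r>0\}$, where $e$ runs over the local parallel unit normal fields of $A$. The axis may be disconnected or empty.
\end{definition}

\subsection{Warped products and their analytic continuation}

For a distribution $\cD$ and a section $Y$ of $\cD^\perp$ define $C_Y\in\mathrm{End}(\cD)$ by $C_Ye=(\nabla_eY)^\cD$. This is tensorial in $Y$. We call $\cD$ \emph{umbilic} if every $C_Y$ is a multiple of the identity. In that case $\cD$ is integrable and its leaves are totally umbilic. If $\nu$ is a normal field with values in $\cD$ or its complexification, then \eqref{eq:normal} gives
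\begin{equation}\label{eq:eigen}
C_Y^{\mathsf T}\nu=-\ip{H}{Y}\nu .
\end{equation}

The warped product $N\times_wF$ is $N\times F$ with the metric $g_N+w^2g_F$, where $w$ is a positive function on $N$.

\begin{theorem}[Hiepko \cite{Hie79}]\label{thm:hiepko}
Suppose that $\cD^\perp$ is autoparallel, that $\cD$ is umbilic, and that the leaves of $\cD$ have parallel mean curvature vector. Then the manifold is locally a warped product $N\times_wF$ with $\cD=TF$. If it is complete and simply connected, this holds globally, with $N$ and $F$ complete.
\end{theorem}

Let $d=\dim F$. The fibers have mean curvature vector $-\nabla\log w$. For a unit vector $Y$ tangent to $N$ and orthonormal vectors $e,e'$ tangent to $F$, the sectional curvatures are
\begin{equation}\label{eq:warpcurv}
K(Y,e)=-\frac{\nabla^2w(Y,Y)}{w},\qquad K(e,e')=\frac{k-|\nabla w|^2}{w^2},
\end{equation}
where $k$ is the corresponding sectional curvature of $g_F$. Moreover,
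\begin{equation}\label{eq:laplace}
\Delta\log w=\frac{\Delta_Nw}{w}+(d-1)|\nabla\log w|^2 .
\end{equation}
If $\vol_\cD$ is a unit volume form of $\cD$, then the forms $\kappa=w\vol_\cD$ and $\eta=\exd w\wedge\vol_\cD$ satisfy the Killing--Yano equation
\begin{equation}\label{eq:KY}
\nabla_X\kappa=\iota_X\eta .
\end{equation}
Indeed, both sides equal $(Xw)\vol_\cD$ for $X\in\cD^\perp$, and $-\exd w\wedge\iota_X\vol_\cD$ for $X\in\cD$. The next statement is Nomizu's extension theorem for Killing fields \cite{Nom60}, adapted to the standard prolongation of \eqref{eq:KY}, for which see \cite{Sem03}.

\begin{proposition}\label{prop:extend}
A nonzero solution $(\kappa,\eta)$ of \eqref{eq:KY} on a connected open subset of $\tM$ extends to an analytic solution on $\tM$, and $\kappa$, $\eta$ have no common zero.
\end{proposition}

\begin{proof}
Differentiation gives $\iota_Y\nabla_X\eta-\iota_X\nabla_Y\eta=R(X,Y)\kappa$. A tensor which is symmetric in its first two arguments and skew in its second and third is zero. Hence this equation expresses $\nabla\eta$ linearly in terms of $\kappa$, and $(\kappa,\eta)$ is parallel for an analytic connection on $\bigwedge^d\oplus\bigwedge^{d+1}$. On a coordinate ball, radial parallel transport of a parallel germ gives an analytic section that is parallel near the center, and therefore on the whole ball. So the germ continues along every path, and $\tM$ is simply connected.
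\end{proof}

\subsection{Examples}

\begin{example}
Changing the length of the normal vector of a totally geodesic foliation keeps the leaves totally geodesic. Thus, for a closed analytic manifold $L$ and a positive analytic function $f$ on $L\times S^1$, the metric $g_L+f^2\exd t^2$ has a pencil with empty axis. Similarly, adding $h\,(x^1\exd x^2-x^2\exd x^1)^2$ to the round metric of $S^n$, with $h$ positive and analytic, gives a pencil with axis $\{x^1=x^2=0\}$.
\end{example}

\begin{example}\label{exa:warped}
If $L\subset F$ is a totally geodesic hypersurface, then so is $N\times L\subset N\times_wF$. When $F$ is a surface or a space form, these hypersurfaces depend on $\dim F$ parameters. Ellipsoids of revolution are examples in which $w$ tends to zero.
\end{example}

\begin{remark}
Every closed manifold has a smooth metric containing a Riemannian cylinder $S^{n-1}\times[0,1]$. Hence Theorem \ref{thm:main} and Corollary \ref{cor:aspherical} fail without analyticity.
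\end{remark}

\section{Intersections of totally geodesic foliations}\label{sec:three}

In this section we show that three pairwise oblique totally geodesic foliations force a warped product. The pointwise algebra is in \S\ref{sec:algebra}, the local statement in \S\ref{sec:local}, and the global one in \S\ref{sec:global}.

\subsection{Eigenvectors of the curvature}\label{sec:algebra}

\begin{definition}
A real or complex tangent vector $v$ at $x$ with $\ip vv\neq0$ is \emph{principal} if $\cR$ commutes with the reflection in $v^\perp$. A subspace of $T_xM$ is principal if all its nonzero vectors are.
\end{definition}

Equivalently, $\cR$ preserves $v\wedge T_xM$, or $R(X,Y)v=0$ for all $X,Y\perp v$. By \eqref{eq:normal}, normal fields are principal. For homogeneous spaces, an orthogonal decomposition of the normals similar to the one below is used in \cite{Nik15}.

\begin{proposition}\label{prop:algebra}
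Let $D\subset T_xM$ be a subspace of dimension at least two.
\begin{itemize}
\item[(a)] If the complexification of $D$ is spanned by two oblique principal vectors, then $D$ is principal.
\item[(b)] If $D$ is principal, then $\cR$ preserves $\bigwedge^2D^\perp$, and there is a unique $B\in\mathrm{End}(T_xM)$ such that every $v\in D$ satisfies
\begin{equation}\label{eq:B}
\cR(v\wedge z)=v\wedge Bz\qquad\text{for all }z\in T_xM .
\end{equation}
The operator $B$ is symmetric and acts on $D$ as a scalar $K$.
\item[(c)] In the situation of {\rm(b)}, the space $E\supset D$ of all solutions $v\in T_xM$ of \eqref{eq:B} is principal. Every real principal vector lies in $E$ or in $E^\perp$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\bigwedge^2T_xM=\bigwedge^2D\oplus(D\otimes D^\perp)\oplus\bigwedge^2D^\perp$. Let $G$ be the group generated by the two given reflections in case (a), and let $G=\mathrm O(D)$ in case (b). Reflections along oblique vectors have no common eigenline in the plane. Hence in both cases the complexifications of $\bigwedge^2D$, $D$ and $\RR$ are irreducible and pairwise non-isomorphic $G$-modules. By Schur's lemma $\cR$ preserves the three summands, is a scalar $K$ on the first, and has the form $\Id\otimes B'$ on the second. Thus \eqref{eq:B} holds with $B=K\,\Id_D\oplus B'$. In particular $D$ is principal. The operator $B$ is unique because a vector proportional to every $v\in D$ is zero.

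The space $E$ is principal by \eqref{eq:B}. Suppose that $v$ is real and principal, and lies neither in $E$ nor in $E^\perp$. By (a), $v$ and $e$ span a principal plane for a dense set of $e\in E$. Hence $E+\RR v$ is principal. By uniqueness, its operator in (b) is again $B$. So $v\in E$, a contradiction.
\end{proof}

We call $E$ the \emph{block} of $D$. By (b), $B$ acts as $K$ on all of $E$. If $\cD$ is a principal distribution of rank at least two, then its blocks are defined by linear equations with analytic coefficients. So they form a distribution $\cE$ near each point of a dense open set.

\subsection{The local warped product}\label{sec:local}

\begin{definition}
A distribution $\cD$ of rank at least two on an open set is \emph{admissible} if it is principal and $\cD^\perp$ is autoparallel. It is \emph{warping} if it is admissible and umbilic.
\end{definition}

\begin{proposition}\label{prop:warping}
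A warping distribution is locally the tangent bundle of the fibers of a warped product $N\times_wF$, where $F$ is a surface or has constant curvature.
\end{proposition}

\begin{proof}
Let $H_\cD$ be the mean curvature vector of the leaves. For $e,e',e''\in\cD$ we have $R(e,e')e''\in\cD$ by Proposition \ref{prop:algebra}(b). The Codazzi equation becomes $\ip{e'}{e''}\nabla^\perp_eH_\cD=\ip{e}{e''}\nabla^\perp_{e'}H_\cD$. Since the rank is at least two, $H_\cD$ is parallel and Theorem \ref{thm:hiepko} applies. All planes in $\cD_x$ have curvature $K$, so $F$ is pointwise isotropic by \eqref{eq:warpcurv}. If $\dim F\geq3$, it has constant curvature by Schur's theorem.
\end{proof}

\begin{proposition}\label{prop:bianchi}
A distribution of blocks $\cE$ of rank at least three is umbilic.
\end{proposition}

\begin{proof}
Take an orthonormal frame $(e_a,e_i)$, with indices $a,b$ for $\cE$ and $i,j$ for $\cE^\perp$. Greek indices run over both ranges and repeated indices are summed. Let $\omega^\alpha$ be the dual coframe, let $\nabla e_\beta=\omega^\alpha_\beta e_\alpha$, and let $\Omega^{\alpha\beta}$ be the 2-form dual to $\cR(e_\alpha\wedge e_\beta)$. Put $P=B-K\,\Id$, $\sigma^i=\ip{Pe_i}{\cdot}$ and $\Theta^{\alpha\beta}=\Omega^{\alpha\beta}-K\omega^\alpha\wedge\omega^\beta$. By Proposition \ref{prop:algebra},
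\[
\Theta^{ab}=0,\qquad\Theta^{ai}=\omega^a\wedge\sigma^i,
\]
and the forms $\sigma^i$ and $\Theta^{ij}$ vanish whenever an argument lies in $\cE$. The second Bianchi identity reads
\[
\exd\Theta^{\alpha\beta}+\omega^\alpha_\gamma\wedge\Theta^{\gamma\beta}+\omega^\beta_\gamma\wedge\Theta^{\alpha\gamma}=-\exd K\wedge\omega^\alpha\wedge\omega^\beta .
\]
Its components with $(\alpha,\beta)=(a,b)$ and $(a,i)$ are
\begin{align}
(\omega^a_i\wedge\omega^b+\omega^a\wedge\omega^b_i)\wedge\sigma^i&=\omega^a\wedge\omega^b\wedge\exd K,\label{eq:b1}\\
\omega^a_j\wedge(\Theta^{ji}-\omega^j\wedge\sigma^i)&=\omega^a\wedge(\exd\sigma^i+\omega^i_j\wedge\sigma^j+\exd K\wedge\omega^i).\label{eq:b2}
\end{align}
Let $C$ be the tensor of $\cE$ defined in \S\ref{sec:prelim}, so that $\omega^a_j(e)=\omega^a(C_{e_j}e)$ for $e\in\cE$. Take $e,e'\in\cE$ and $Y,Y'\in\cE^\perp$.

Evaluating \eqref{eq:b1} on $(e,e',Y)$ shows that $C_{PY}$, acting as a derivation, is a scalar on $\bigwedge^2\cE$. In rank at least three this representation of $\mathfrak{gl}(\cE)$ is faithful, so $C_{PY}$ is scalar. Evaluating \eqref{eq:b2} on $(e,Y,Y')$ shows that $(\Theta^{ji}-\omega^j\wedge\sigma^i)(Y,Y')\,C_{e_j}$ is scalar for each $i$.

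Let $\ell$ be a linear functional on $\mathrm{End}(\cE_x)$ with $\ell(\Id)=0$, and set $v=\sum_j\ell(C_{e_j})e_j\in\cE_x^\perp$. The two conclusions above say that
\[
Pv=0,\qquad(\cR-K)(v\wedge e_i)=v\wedge Pe_i .
\]
Also $(\cR-K)(v\wedge e_a)=-e_a\wedge Pv=0=v\wedge Pe_a$. Thus $v$ solves \eqref{eq:B}, so it lies in $\cE_x\cap\cE_x^\perp=0$. Since $\ell$ was arbitrary, every $C_{e_j}$ is scalar.
\end{proof}

The complement $\cE^\perp$ need not be autoparallel. We find a warping distribution between $\cD$ and $\cE$ instead.

\begin{proposition}\label{prop:enlarge}
Let $\cD$ be admissible, with blocks of dimension at least three. Then on a smaller open set $\cD$ is contained in a warping distribution.
\end{proposition}

\begin{proof}
We may assume that the blocks form a distribution $\cE$, which is umbilic by Proposition \ref{prop:bianchi}. Let $C$ now be the tensor of $\cD$. Since $\cD^\perp$ is autoparallel, $\cD$ is parallel along $\cD^\perp$. For sections $X,Y$ of $\cD^\perp$ and $e$ of $\cD$, taking the $\cD$-component in the definition of $R(X,e)Y$ gives the usual Riccati equation
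\begin{equation}\label{eq:riccati}
\nabla_X(C_Y)=C_{\nabla_XY}-C_YC_X+(R(X,\cdot)Y)^\cD .
\end{equation}
The last term commutes with $\mathrm O(\cD)$, so it is scalar.

After shrinking the open set, the vectors $Y\in\cD^\perp$ for which $C_Y$ is scalar form a distribution. Call its orthogonal complement $\cD_1$. By \eqref{eq:riccati}, $\cD_1^\perp$ is autoparallel. It contains $\cE^\perp$ because $\cE$ is umbilic. Hence $\cD\subset\cD_1\subset\cE$, and $\cD_1$ is admissible with the same blocks. If $\cD_1=\cD$, then $\cD$ is umbilic. Otherwise we repeat the construction with $\cD_1$. The rank increases at each step, so the process ends.
\end{proof}

\begin{theorem}\label{thm:three}
Let $\nu_1,\nu_2,\nu_3$ be pairwise oblique normal fields on an open set. Assume that $\nu_3$ is real, and that $\nu_1,\nu_2$ are real or complex conjugate. Then a smaller open set carries a warping distribution.
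\end{theorem}

\begin{proof}
Let $\cD$ be the real plane field whose complexification is spanned by $\nu_1,\nu_2$. It is principal by Proposition \ref{prop:algebra}(a), and $\cD^\perp$ is autoparallel by \eqref{eq:normal}. We may assume that its blocks have constant dimension. If this dimension is at least three, apply Proposition \ref{prop:enlarge}. Otherwise $\nu_3\in\cD$ by Proposition \ref{prop:algebra}(c). By \eqref{eq:eigen} each $C_Y^{\mathsf T}$ then has three distinct eigenlines in a plane. So it is scalar and $\cD$ is warping.
\end{proof}

\begin{corollary}\label{cor:m2}
If $m\geq2$, then some open subset of $M$ carries a warping distribution.
\end{corollary}

\begin{proof}
One of the sets $S$ contains an embedded analytic surface. In suitable coordinates $(y,h)$ on $M$ the corresponding hypersurfaces are graphs $h=u(y,t,s)$, and $(y,t,s)\mapsto(y,u,\exd_yu)$ is an embedding. In particular $u_t(y_0,0,0)\neq0$ for some $y_0$. Each small fixed value of $s$ gives a totally geodesic foliation near the point $(y_0,u(y_0,0,0))$. The tangent hyperplanes of these foliations at that point are distinct and close to each other. Apply Theorem \ref{thm:three} to three of them.
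\end{proof}

\begin{remark}
Two foliations do not suffice, as the following known example shows (see \cite{Tsu96,Nik15}). Fix $0<s<1$ and a basis of $\mathfrak{sl}(2,\RR)$ with $[X,U]=U$, $[X,V]=-V$ and $[U,V]=2sX$. Take the left-invariant metric in which these are unit vectors, $X\perp U,V$ and $\ip UV=s$. The subalgebras spanned by $X,U$ and by $X,V$ define oblique totally geodesic foliations, but their normals span a contact distribution.
\end{remark}

\subsection{The global warped product}\label{sec:global}

\begin{theorem}\label{thm:global}
If some open subset of $M$ carries a warping distribution, then alternative {\rm(b)} of Theorem \ref{thm:main} holds.
\end{theorem}

\begin{proof}
Among all warping distributions on open subsets of $\tM$ choose one, $\cD$, of maximal rank $d$. By Propositions \ref{prop:warping} and \ref{prop:extend}, it gives a solution $(\kappa,\eta)$ of \eqref{eq:KY} on $\tM$. Let $A$ be the zero set of $\kappa$, and put $U=\tM\setminus A$ and $w=|\kappa|$.

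At a point of $A$ the $(d+1)$-form $\eta$ is nonzero, so $X\mapsto\nabla_X\kappa=\iota_X\eta$ has rank at least $d+1$. Hence $A$ is locally contained in a submanifold of codimension at least three, and $U$ is connected and simply connected. By analytic continuation, $\kappa$ is decomposable and extends $\cD$ to a warping distribution on $U$. For the same reason the leaves have mean curvature vector $-\nabla\log w$, and $|\eta|=|\nabla w|$ on $U$. If $A$ is empty, the decomposition follows from Theorem \ref{thm:hiepko} and Proposition \ref{prop:warping}.

Suppose that $x\in A$. By \eqref{eq:warpcurv}, the fiber metric $w^{-2}g|_\cD$ has curvature
\[
k=K|\kappa|^2+|\eta|^2 .
\]
This function is constant along $\cD^\perp$, and $K$ is bounded. Let $\gamma$ be a geodesic with $\gamma(0)=x$ and $\iota_{\dot\gamma(0)}\eta\neq0$. It lies in $U$ for small positive times. By \eqref{eq:KY} the form $\iota_{\dot\gamma}\kappa$ is parallel, hence zero, so $\gamma$ is tangent to $\cD^\perp$. Letting the time tend to zero gives $k=|\eta(x)|^2$ on this segment. Such segments fill an open set, so $k$ is a positive constant on $U$. We scale $\kappa$ so that $k=1$.

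The local projections to the fiber can now be taken with values in $S^d$, and they are unique up to $\mathrm O(d+1)$. Since $U$ is simply connected, they combine to a submersion $q\colon U\to S^d$ with $\ker\exd q=\cD^\perp$. The function $w$ is constant along any lift of a path in $S^d$ that is tangent to $\cD$. So such lifts have finite length and stay away from $A$, and they exist by completeness. Thus $\cD$ is a complete flat connection for $q$. As $S^d$ is simply connected, $U=N\times_wS^d$ with $N$ a fiber of $q$. The antipodal map of $S^d$ extends to an isometry of the metric completion $\tM$ of $U$. It moves points by at most $\pi w$, so its fixed set is exactly $A$. Hence $A$ is a totally geodesic submanifold.

It remains to prove invariance. Two $\Gamma$-translates $\cD',\cD''$ of $\cD$ are analytic on the connected intersection of their domains. So they coincide or differ on a dense open set. Suppose that they differ and are not orthogonal on some open set, where we may assume that their sum has constant rank. By Proposition \ref{prop:algebra}(c), $\cD''$ lies in the block of $\cD'$. Then $\cD'+\cD''$ is admissible of rank greater than $d$, and Proposition \ref{prop:enlarge} contradicts the choice of $d$. Distinct translates are therefore orthogonal, and the stabilizer $\Gamma'$ of $\cD$ has index at most $n/d$. Since $\cD$ determines $\nabla\log w$, the group $\Gamma'$ preserves $\kappa$ up to constant factors. So it preserves $A$ and the decomposition.
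\end{proof}

\begin{remark}\label{rmk:invariance}
In alternative (b), the subgroup $\Gamma'$ of finite index acts by isometries on $N$ and by homotheties on $F$, and it preserves $\nabla\log w$. A complete manifold with a homothety that is not an isometry is flat, as one sees by iterating towards the fixed point. Hence $w$ itself is $\Gamma'$-invariant unless $F$ is flat.
\end{remark}

\section{One-parameter families and the characterization}\label{sec:one}

In this section we treat the case $m=1$, which is assumed until Theorem \ref{thm:main}. In \S\ref{sec:normalization} the one-parameter families are assembled into a closed foliated $n$-manifold mapping to $M$. In \S\ref{sec:folds} we show that this map has no folds, and in \S\ref{sec:pencils} we deduce that it defines a pencil.

\subsection{Normalization}\label{sec:normalization}

We use the Puiseux parametrization of curves. A germ of a real-analytic set of dimension at most one is a point, or a finite union of branches that meet only at the origin. Each branch is the image of an analytic germ defined on $(\RR,0)$ whose holomorphic extension is injective. This germ is unique up to an analytic change of parameter, and it is an immersion away from $0$.

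Let $\hZ$ be the set of pairs consisting of a point of $Z$ and a branch of the transversal set $S$ at that point. By Proposition \ref{prop:Z}, the parametrizations of the branches make $\hZ$ a nonempty closed analytic $n$-manifold with an analytic foliation of codimension one. Let
\[
j\colon\hZ\to\PP T^*M,\qquad\pi\colon\hZ\to M
\]
be the natural maps. The map $j$ is locally injective, and so is its holomorphic extension. The points at which $j$ is not an immersion form finitely many compact leaves, which we call \emph{singular}. The map $\pi$ immerses each leaf as a totally geodesic hypersurface.

Every point of $\hZ$ lies in a \emph{graph chart}. By this we mean a foliated chart $(y,t)\in\BB^{n-1}\times I$, with $I$ an interval, together with analytic coordinates on $M$ in which
\[
\pi(y,t)=(y,u(y,t)),\qquad j(y,t)=(y,u,\exd_yu).
\]
We also require that $j$ is injective on the chart, and that no two of its values at the same point of $M$ are perpendicular. The critical points of $\pi$ are the zeros of $u_t$, or equivalently of the Jacobi function. The other points are called \emph{regular}. Distinct regular points of a graph chart with the same image define oblique normal fields near that image.

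\begin{definition}
A \emph{fold} is a point $(y,t)$ of a graph chart at which the function $u_t(y,\cdot)$ changes sign.
\end{definition}

At a fold, $u(y,\cdot)$ has a strict local extremum. Hence there is a continuous arc of pairs of distinct regular points with equal images, in which both points converge to the fold.

\begin{proposition}\label{prop:critical}
Let $(y_0,t_0)$ be a critical point of $\pi$ that is not on a singular leaf. Then either $u_t(y_0,\cdot)$ vanishes identically, or $(y_0,t_0)$ is a limit of folds.
\end{proposition}

\begin{proof}
Since $j$ is an immersion at this point, $\exd_yu_t(y_0,t_0)\neq0$. If $u_t(y_0,\cdot)\not\equiv0$, there are values $t_1$ arbitrarily close to $t_0$ with $u_t(y_0,t_1)\neq0$. One can then choose $y$ arbitrarily close to $y_0$ so that $u_t(y,t_0)$ and $u_t(y,t_1)$ have opposite signs.
\end{proof}

\subsection{Geodesics in the intersection of two nearby hypersurfaces}\label{sec:folds}

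\begin{proposition}\label{prop:nofolds}
If no open subset of $M$ carries a warping distribution, then there are no folds.
\end{proposition}

\begin{proof}
We first describe the space of intersections
\[
Q=\{(z_1,z_2)\in\hZ\times\hZ\mid\pi(z_1)=\pi(z_2),\ j(z_1)\neq j(z_2)\}.
\]
Two distinct hyperplanes span the tangent space of $M$. Hence $Q$ is an analytic $n$-manifold, and transverse coordinates $t_1,t_2$ of the two factors define local submersions $Q\to\RR^2$. Their fibers foliate $Q$, and the leaves are immersed in $M$ as totally geodesic submanifolds of dimension $n-2\geq1$. We give them the induced metrics. If $\nu_i$ is a unit normal of $j(z_i)$, then
\[
c=\ip{\nu_1}{\nu_2}^2\colon Q\to[0,1)
\]
is analytic and proper. It is constant on the leaves, along which both normals are parallel. In particular the geodesics of the leaves are defined for all times.

Along such a geodesic $\gamma$, continue the coordinates $t_i$ by holonomy and the normals $\nu_i$ by parallel transport. This gives Jacobi functions $f_1,f_2\colon\RR\to\RR$. If $c>0$, then $K(\dot\gamma,\nu_1)=K(\dot\gamma,\nu_2)$ by Proposition \ref{prop:algebra}(a) and (b). By \eqref{eq:jacobi}, $f_1$ and $f_2$ then solve the same equation $f''=-K(\dot\gamma,\nu_1)f$. Thus
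\[
W=f_1f_2'-f_1'f_2
\]
is constant along $\gamma$.

Fix a Riemannian distance on $\hZ$, and $\delta>0$ such that any two points at distance at most $\delta$ lie in a graph chart. The pairs with equal images at distance exactly $\delta$ form a compact subset of $Q$, on which $c\leq c_0$ for some $c_0\in(0,1)$. Call a pair in $Q$ \emph{close} if its distance is less than $\delta$ and $c>c_0$. By continuity, a leaf of $Q$ that contains one close pair consists of close pairs.

Now suppose that there is a fold. The arc of pairs converging to it lies in a connected component $Q_0$ of $Q$, and $c$ tends to $1$ along the arc. So $c$ is not constant on $Q_0$. Moreover $Q_0$ contains an open set $O$ of close pairs of regular points. The map $O\to M$ is a local diffeomorphism. We will choose a geodesic starting in $O$ with two properties.

The first property is $W\neq0$. For a unit vector $Y$ tangent to a leaf at a point of $O$ one has $W=f_1f_2\ip{H_1-H_2}{Y}$, where $H_i$ is the field in \eqref{eq:normal} for $\nu_i$. If this vanished for an open set of vectors $Y$, then by \eqref{eq:eigen} the span of $\nu_1,\nu_2$ would be umbilic on an open set. It would then be warping, contrary to the hypothesis. So $W\neq0$ for an open dense set of initial vectors over $O$.

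The second property is that, after possibly exchanging the two indices,
\begin{equation}\label{eq:diverge}
\int_0^\infty f_1^{-2}\,\exd\tau=\int_{-\infty}^0f_1^{-2}\,\exd\tau=\infty .
\end{equation}
We claim that this holds for a dense set of initial vectors over $Q_0$. Write $\exd c=\beta_1+\beta_2$ with $\beta_i=(\partial c/\partial t_i)\exd t_i$. Coordinate changes act on $t_1$ and $t_2$ separately. Hence the $\beta_i$ are globally defined analytic 1-forms, invariant under holonomy. We may assume that $\beta_1\not\equiv0$ on $Q_0$. The form $f_1\exd t_1=\ip{\exd\pi}{\nu_1}$ is globally defined up to sign. So
\[
\varphi=|f_1|\big/|\partial c/\partial t_1|
\]
is a well-defined continuous function on the saturated open set $\{\beta_1\neq0\}$. Along each geodesic in this set it is a constant multiple of $|f_1|$. There are two cases.
\begin{itemize}
\item If $\beta_2\equiv0$ on $Q_0$, then $\beta_1=\exd c$. So $\varphi$ is bounded on each regular level set of $c|_{Q_0}$, these being compact. By Sard's theorem and analyticity, such level sets have dense union in $Q_0$. All geodesics in them satisfy \eqref{eq:diverge}.
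\item If $\beta_2\not\equiv0$ on $Q_0$, then $|\beta_1\wedge\beta_2|$ is an invariant transverse measure of full support. Together with the Liouville measures of the leaves, it gives a measure of full support that is invariant under the geodesic flow of the leaves. This measure is finite over each compact saturated set $Q_0\cap\{c\leq b\}$, $b<1$. By Poincar\'e recurrence, almost every orbit stays in a compact subset of $\{\beta_1\neq0\}$ for a set of times of infinite measure in each half-line. Such orbits satisfy \eqref{eq:diverge}.
\end{itemize}

Choose a geodesic starting in $O$ with both properties. If $f_1$ has no zero, then $(f_2/f_1)'=Wf_1^{-2}$ and \eqref{eq:diverge} show that $f_2/f_1$ takes every real value. So in any case one of $f_1,f_2$ vanishes at some time. The other does not vanish at that time, since $W\neq0$. We thus reach a close pair consisting of a regular point $z=(y,t)$ and a critical point $z'=(y,t')$ of one graph chart.

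The leaf of $z'$ is not singular, because it contains the regular point from which we started. Also $u_t(y,\cdot)\not\equiv0$, because $z$ is regular. By Proposition \ref{prop:critical} there are folds arbitrarily near $z'$. Hence there are two distinct regular points near $z'$ with a common image, arbitrarily near $\pi(z)$. This image has a third regular preimage near $z$. The three points lie in one graph chart and define pairwise oblique normal fields. By Theorem \ref{thm:three} this contradicts the hypothesis.
\end{proof}

\subsection{Pencils and the main theorem}\label{sec:pencils}

\begin{proposition}\label{prop:immersion}
If no open subset of $M$ carries a warping distribution, then $\hZ$ has no singular leaves.
\end{proposition}

\begin{proof}
Suppose that $\{t=0\}$ lies in a singular leaf, and choose the graph chart so that $u(y,0)=0$. Then $u=t^p\tilde u(y,t)$ with $p\geq2$ and $\tilde u(\cdot,0)\not\equiv0$. We work near a point $(y_0,0)$ where $\tilde u\neq0$. If $p$ is even, this point is a fold, which contradicts Proposition \ref{prop:nofolds}.

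If $p$ is odd, replace $t$ by the coordinate $r=t\tilde u^{1/p}$, so that $\pi(y,r)=(y,r^p)$. The unit normal $\nu(y,r)$ extends holomorphically to small complex $r$. For $r\neq0$ equation \eqref{eq:normal} is an analytic identity in $(y,r)$, so it persists for complex $r$. Let $\zeta=e^{2\pi i/p}$. On the real open set of points $(y,r^p)$ with $r>0$ small we obtain three normal fields
\[
\nu(y,\zeta r),\qquad\nu(y,\bar\zeta r),\qquad\nu(y,r).
\]
The first two are complex conjugate and the third is real. They are pairwise non-proportional, since the holomorphic extension of $j$ is injective. They are pairwise non-orthogonal, since all are close to $\nu(y,0)$. By Theorem \ref{thm:three} this contradicts the hypothesis.
\end{proof}

\begin{proposition}\label{prop:pencil}
If no open subset of $M$ carries a warping distribution, then a finite cover of $M$ carries a totally geodesic pencil.
\end{proposition}

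\begin{proof}
Let $z$ be a critical point of $\pi$ and let $x=\pi(z)$. By Propositions \ref{prop:critical}, \ref{prop:nofolds} and \ref{prop:immersion}, the critical set in a graph chart at $z$ is $A_0\times I$, where $A_0\subset\BB^{n-1}$ is a hypersurface. On this set $u$ does not depend on $t$. So all hypersurfaces of the chart contain a common submanifold $A\ni x$ of codimension two, along which their tangent hyperplanes are distinct. As a transverse intersection of two of them, $A$ is totally geodesic.

Let $\ell$ be the projective line of hyperplanes containing $T_xA$. An arc of $\ell$ lies in the analytic set $Z$, so $\ell\subset Z$. Each of the corresponding hypersurfaces contains $A$ near $x$ and has a normal that is parallel along $A$. Hence the normal bundle of $A$ is flat. These hypersurfaces are the sets $\{\exp(re(a))\mid a\in A,\ |r|<\varepsilon\}$, with $e$ a parallel unit normal field.

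Their tangent hyperplanes form an $n$-dimensional submanifold of $\PP T^*M$ contained in $Z$. It is the real blow-up along $A$ of a neighborhood of $x$. This submanifold selects a branch at each of its points, so it lifts to an open neighborhood of $z$ in $\hZ$. On that neighborhood $\pi$ is the blow-down map.

Let $M'$ be obtained from $\hZ$ by collapsing each connected component of each fiber of $\pi$. This is a compact Hausdorff space. By the above description, the induced map $M'\to M$ is a local homeomorphism, and hence a finite covering. The foliation of $\hZ$ defines a totally geodesic pencil on each component of $M'$. Its axis is the image of the critical set.
\end{proof}

We can now prove the characterization.

\begin{theorem}\label{thm:main}
Let $M$ be a closed analytic Riemannian manifold of dimension $n\geq3$. Then $M$ contains infinitely many complete totally geodesic hypersurfaces if and only if at least one of the following holds:
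\begin{itemize}
\item[(a)] A finite cover of $M$ carries a totally geodesic pencil.
\item[(b)] One has $\tM\setminus A=N\times_wF$, where $F$ is complete and simply connected, and is a surface or a space form of dimension at least three. Either $A$ is empty, or $F$ is a round sphere and $A$ is a totally geodesic submanifold of codimension at least three along which $w$ tends to zero. A subgroup of finite index in $\pi_1(M)$ preserves this decomposition.
\end{itemize}
If neither holds, then every complete totally geodesic hypersurface of $M$ is closed.
\end{theorem}

\begin{proof}
Each of (a) and (b) gives a totally geodesic foliation of an open subset of $M$, by Definition \ref{def:pencil} and Example \ref{exa:warped}. Then $m\geq1$ and there are uncountably many complete hypersurfaces.

Suppose that neither holds. By Theorem \ref{thm:global} there is no warping distribution. Corollary \ref{cor:m2} excludes $m\geq2$, and Proposition \ref{prop:pencil} excludes $m=1$. So $m=0$, and $Z$ has finitely many leaves, all compact.
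\end{proof}

\section{Rigidity under curvature and topological assumptions}\label{sec:rigidity}

In this section we derive the three corollaries stated in the introduction. Their hypotheses pass to finite covers. So in the proofs we may assume that $M$ is orientable, that the pencil in (a) is defined on $M$, and that the decomposition in (b) is $\Gamma$-invariant.

\subsection{Two obstructions to pencils}

When the axis is empty, part (a) below is a classical integral formula (see \cite{Osh81}) and part (b) is a case of a theorem of Carri\`ere \cite{Car84}. Near the axis we imitate Cheeger's deformation \cite{Che73}. We use Gromov's inequality \cite[\S0.5]{Gro82}: if $M$ has smooth metrics with Ricci curvature uniformly bounded below and volume tending to zero, then its simplicial volume $\|M\|$ vanishes.

\begin{proposition}\label{prop:obstruction}
Let $M$ carry a totally geodesic pencil with axis $A$ and unit normal $\pm\nu$. Then:
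\begin{itemize}
\item[(a)] $\int_M\Ric(\nu,\nu)=2\pi\vol(A)$.
\item[(b)] $\|M\|=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Near $A$ use polar Fermi coordinates $(r,t)$ with respect to a parallel normal frame, so that the leaves are the level sets of $t$. Each leaf extends across $A$ with $r$ as signed distance, and its Jacobi function $f$ extends with it. Along $A$ we have $f=0$ and, for a suitable sign of $\nu$, $\grad f=\grad r$. We also have $\Hess f=0$ there by \eqref{eq:jacobi}, and $\Hess r=0$ because $A$ is totally geodesic. Hence
\begin{equation}\label{eq:expansion}
f=r+O(r^3),\qquad\Hess r=O(r).
\end{equation}
These are Taylor expansions, uniform in $t$, and may be differentiated along the leaves.

The field $H=\nabla_\nu\nu=-\grad\log|f|$ is well defined on $M\setminus A$. Using $\ip{\nabla_\nu H}{\nu}=-|H|^2$ and \eqref{eq:jacobi} we get
\[
\operatorname{div}H=-\operatorname{tr}(\Hess f)/f=\Ric(\nu,\nu).
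\]
Near $A$ one has $H=-\partial_r/r+O(1)$. The divergence theorem on the complement of a thin tube around $A$ gives (a).

For (b), choose a smooth positive function $\rho$ on $M\setminus A$ that equals $r^2/f$ near $A$. There $\rho\nu$ is dual to the smooth form $r^2\exd t$, so $\rho^2\nu\otimes\nu$ is a smooth tensor on $M$. Define smooth metrics by
\[
g_\varepsilon^{-1}=g^{-1}+\varepsilon^{-2}\rho^2\,\nu\otimes\nu .
\]
They differ from $g$ only in that the length of $\nu$ is multiplied by $\psi(\rho)/\rho$, where $\psi(\rho)=\varepsilon\rho(\varepsilon^2+\rho^2)^{-1/2}$. So their volumes tend to zero with $\varepsilon$. The leaves remain totally geodesic, with the same induced metrics. The Jacobi function becomes $f_\varepsilon=b\,\psi(\rho)$ with $b=f/\rho$. By \eqref{eq:jacobi}, the curvature operator of $g_\varepsilon$ is the direct sum of that of the leaf and of $-\Hess f_\varepsilon/f_\varepsilon$. On a leaf,
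\[
\frac{\Hess f_\varepsilon}{f_\varepsilon}=\frac{\Hess b}{b}+\frac{\psi'}{\psi}\Big(\Hess\rho+\frac{\exd\rho\otimes\exd b+\exd b\otimes\exd\rho}{b}\Big)+\frac{\psi''}{\psi}\,\exd\rho\otimes\exd\rho .
\]
We have $\psi''\leq0$ and $0\leq\psi'/\psi\leq1/\rho$. By \eqref{eq:expansion}, $\rho=r+O(r^3)$ and $b=1+O(r^2)$ near $A$. So the first term is bounded and the expression in parentheses is $O(\rho)$. The right side is therefore bounded above independently of $\varepsilon$, and Gromov's inequality applies.
\end{proof}

\subsection{Nonpositive curvature}

\begin{corollary}\label{cor:npc}
A closed analytic manifold $M$ of dimension $n\geq 3$ and nonpositive sectional curvature contains infinitely many complete totally geodesic hypersurfaces if and only if $\tM$ has a Riemannian factor which is a line, a surface or a hyperbolic space. In particular, if $M$ has rank one and is not hyperbolic, then these hypersurfaces are finite in number and closed.
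\end{corollary}

\begin{proof}
Any such factor gives $m\geq1$. For the converse we go through the alternatives of Theorem \ref{thm:main}.

In case (a), Proposition \ref{prop:obstruction}(a) shows that the axis is empty and that $R(\cdot,\nu)\nu=0$. Along any geodesic of a leaf the Jacobi function has no zeros, and it is affine by \eqref{eq:jacobi}. So it is constant. Thus $H=0$, the field $\nu$ is parallel, and $\tM$ splits off a line.

In case (b), suppose that $F$ is a round sphere. By Remark \ref{rmk:invariance}, $w$ attains a positive maximum, and there $K(e,e')>0$ by \eqref{eq:warpcurv}. This is impossible, so $A$ is empty. By \eqref{eq:warpcurv} the function $w$ is convex on $N$. Hence both terms on the right of \eqref{eq:laplace} are nonnegative. The left side is the divergence of a vector field on $M$, so integration shows that $w$ is constant. Thus $F$ is a Riemannian factor, and it is a surface, a Euclidean space or a hyperbolic space.

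Finally, a manifold of rank one has irreducible universal cover. Since $n\geq3$, neither alternative can then hold unless $M$ is hyperbolic.
\end{proof}

\subsection{Aspherical manifolds}

We use Mineyev's theorem \cite{Min01} that for a word-hyperbolic group every real cohomology class of degree at least two is bounded. It implies that a closed orientable aspherical manifold of dimension at least two with such a fundamental group has positive simplicial volume.

\begin{corollary}\label{cor:aspherical}
Let $M$ be a closed aspherical manifold of dimension $n\geq3$ with word-hyperbolic fundamental group. An analytic metric on $M$ with infinitely many complete totally geodesic hypersurfaces, or with a non-closed one, is hyperbolic. If infinitely many of them are closed, then it is arithmetic.
\end{corollary}

\begin{proof}
Since $\|M\|>0$, Proposition \ref{prop:obstruction}(b) excludes a pencil. So alternative (b) of Theorem \ref{thm:main} holds.

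We exclude $A\neq\emptyset$ by a standard argument from Smith theory. The antipodal map of $F$ extends to an involution of the contractible manifold $\tM$ with fixed set $A$. Such a fixed set is $\ZZ_2$-acyclic \cite[Chapter III]{Bre72}. The group $\Gamma$ acts freely and properly on $A$, and $\dim A<n$. This gives
\[
H_n(M;\ZZ_2)=H_n(\Gamma;\ZZ_2)=H_n(A/\Gamma;\ZZ_2)=0,
\]
which is false. So $\tM=N\times_wF$.

If $F$ is flat, the metrics $g_N+\varepsilon^2w^2g_F$ descend to $M$. They are locally isometric to $g$, and their volumes tend to zero with $\varepsilon$. This contradicts $\|M\|>0$.

So $F$ is not flat. By Remark \ref{rmk:invariance}, $w$ lies between positive constants, and $\tM$ is bi-Lipschitz to the Riemannian product $N\times F$. Both factors are complete and contractible. If $\dim N>0$, each of them contains a ray. Then $\tM$ contains a quasi-isometrically embedded Euclidean quadrant, which contradicts word-hyperbolicity. Hence $N$ is a point and $\tM=F$ is a contractible non-flat space form.

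The last assertion follows from \cite[Theorem 1.1]{BFMS21}, by which a closed hyperbolic manifold of dimension at least three with infinitely many closed totally geodesic hypersurfaces is arithmetic.
\end{proof}

\subsection{Einstein metrics}

We use three classical results. Einstein metrics are analytic in harmonic coordinates \cite{DK81}. The universal cover of a closed Ricci-flat manifold is compact or splits off a line \cite{CG71}. A closed manifold with an analytic foliation of codimension one has infinite fundamental group \cite{Hae58}. The maximum principle argument below follows \cite{KK03}.

\begin{corollary}\label{cor:einstein}
A closed Einstein manifold $M$ of dimension $n\geq3$ and nonpositive scalar curvature contains infinitely many complete totally geodesic hypersurfaces if and only if $\tM$ has a Riemannian factor which is a line or a hyperbolic space of dimension at least two.
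\end{corollary}

\begin{proof}
Again any such factor gives $m\geq1$. Conversely, let $\Ric=\Lambda g$ with $\Lambda\leq0$. In case (a) of Theorem \ref{thm:main}, Proposition \ref{prop:obstruction}(a) shows that $\Lambda=0$ and that the axis is empty. So $\tM$ is noncompact and splits off a line.

In case (b), evaluate the Einstein equation on vectors tangent to $F$. By \eqref{eq:warpcurv} and \eqref{eq:laplace},
\[
\Delta\log w=(d-1)kw^{-2}-\Lambda .
\]
In particular $k$ is constant, also when $d=2$. If $k>0$, then $w$ attains a positive maximum by Remark \ref{rmk:invariance}, while the right side is positive. This is impossible, so $k\leq0$ and $A$ is empty. If $k=0$, integration over $M$ gives $\Lambda=0$, and the noncompact manifold $\tM$ splits off a line. If $k<0$, then $w$ is a function on $M$, and evaluation at its extrema gives
\[
(d-1)k\,w_{\max}^{-2}\leq\Lambda\leq(d-1)k\,w_{\min}^{-2}.
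\]
Hence $w$ is constant and $F$ is a hyperbolic factor.
\end{proof}

\begin{thebibliography}{BFMS21}

\bibitem[BFMS21]{BFMS21}
U.~Bader, D.~Fisher, N.~Miller, and M.~Stover.
\newblock Arithmeticity, superrigidity, and totally geodesic submanifolds.
\newblock {\em Ann. of Math. (2)}, 193(3):837--861, 2021.

\bibitem[Bre72]{Bre72}
G.~E. Bredon.
\newblock {\em Introduction to compact transformation groups}.
\newblock Academic Press, New York, 1972.

\bibitem[Car84]{Car84}
Y.~Carri\`ere.
\newblock Les propri\'et\'es topologiques des flots riemanniens retrouv\'ees \`a l'aide du th\'eor\`eme des vari\'et\'es presque plates.
\newblock {\em Math. Z.}, 186:393--400, 1984.

\bibitem[CG71]{CG71}
J.~Cheeger and D.~Gromoll.
\newblock The splitting theorem for manifolds of nonnegative Ricci curvature.
\newblock {\em J. Differential Geom.}, 6:119--128, 1971.

\bibitem[Che73]{Che73}
J.~Cheeger.
\newblock Some examples of manifolds of nonnegative curvature.
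\newblock {\em J. Differential Geom.}, 8:623--628, 1973.

\bibitem[DK81]{DK81}
D.~M. DeTurck and J.~L. Kazdan.
\newblock Some regularity theorems in Riemannian geometry.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 14:249--260, 1981.

\bibitem[FFL24]{FFL24}
S.~Filip, D.~Fisher, and B.~Lowe.
\newblock Finiteness of totally geodesic hypersurfaces.
\newblock arXiv:2408.03430, 2024.

\bibitem[Ghy83]{Ghy83}
\'E.~Ghys.
\newblock Classification des feuilletages totalement g\'eod\'esiques de codimension un.
\newblock {\em Comment. Math. Helv.}, 58:543--572, 1983.

\bibitem[Gro82]{Gro82}
M.~Gromov.
\newblock Volume and bounded cohomology.
\newblock {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 56:5--99, 1982.

\bibitem[Hae58]{Hae58}
A.~Haefliger.
\newblock Structures feuillet\'ees et cohomologie \`a valeur dans un faisceau de groupo\"\i des.
\newblock {\em Comment. Math. Helv.}, 32:248--329, 1958.

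\bibitem[Han26]{Han26}
N.~Hanson.
\newblock Totally geodesic submanifolds in products of non-positively curved manifolds.
\newblock arXiv:2604.01415, 2026.

\bibitem[Hie79]{Hie79}
S.~Hiepko.
\newblock Eine innere Kennzeichnung der verzerrten Produkte.
\newblock {\em Math. Ann.}, 241:209--215, 1979.

\bibitem[KK03]{KK03}
D.-S. Kim and Y.~H. Kim.
\newblock Compact Einstein warped product spaces with nonpositive scalar curvature.
\newblock {\em Proc. Amer. Math. Soc.}, 131:2573--2576, 2003.

\bibitem[KM24]{KM24}
W.~Kry\'nski and O.~Makhmali.
\newblock Lewy curves in para-CR geometry.
\newblock arXiv:2406.04798, 2024.

\bibitem[Low23]{Low23}
B.~Lowe.
\newblock Rigidity of totally geodesic hypersurfaces in negative curvature.
\newblock arXiv:2306.01254, 2023.

\bibitem[Min01]{Min01}
I.~Mineyev.
\newblock Straightening and bounded cohomology of hyperbolic groups.
\newblock {\em Geom. Funct. Anal.}, 11:807--839, 2001.

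\bibitem[MM22]{MM22}
G.~Margulis and A.~Mohammadi.
\newblock Arithmeticity of hyperbolic 3-manifolds containing infinitely many totally geodesic surfaces.
\newblock {\em Ergodic Theory Dynam. Systems}, 42(3):1188--1219, 2022.

\bibitem[MRT26]{MRT26}
J.~Marshall Reber and I.~Terek.
\newblock Finiteness of totally magnetic hypersurfaces.
\newblock {\em SIGMA}, 22:043, 2026.

\bibitem[Nik15]{Nik15}
Y.~Nikolayevsky.
\newblock Totally geodesic hypersurfaces of homogeneous spaces.
\newblock {\em Israel J. Math.}, 207:361--375, 2015.

\bibitem[Nom60]{Nom60}
K.~Nomizu.
\newblock On local and global existence of Killing vector fields.
\newblock {\em Ann. of Math. (2)}, 72:105--120, 1960.

\bibitem[Osh81]{Osh81}
G.~Oshikiri.
\newblock A remark on minimal foliations.
\newblock {\em T\^ohoku Math. J. (2)}, 33:133--137, 1981.

\bibitem[Sem03]{Sem03}
U.~Semmelmann.
\newblock Conformal Killing forms on Riemannian manifolds.
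\newblock {\em Math. Z.}, 245:503--527, 2003.

\bibitem[Tsu96]{Tsu96}
K.~Tsukada.
\newblock Totally geodesic submanifolds of Riemannian manifolds and curvature-invariant subspaces.
\newblock {\em Kodai Math. J.}, 19:395--437, 1996.

\bibitem[Zeg91]{Zeg91}
A.~Zeghib.
\newblock Laminations et hypersurfaces g\'eod\'esiques des vari\'et\'es hyperboliques.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 24:171--188, 1991.

\end{thebibliography}
\end{document}
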